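\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Convex majorization-minimization of every order\\ with polylogarithmically many Hessians per step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Higher-order majorization-minimization methods converge fast on convex problems, but their subproblems were known to reduce to a few Hessian factorizations only up to order three. We give such a reduction for every order. We introduce a class of convex functions that contains the standard higher-order surrogates and all convex polynomials of degree $d$. A randomized method minimizes these functions in $n$ variables to high accuracy with polylogarithmically many Hessians and $\tO(n^{\frac{d-2}{3d-2}+\delta})$ gradients, for any fixed $\delta>0$. Consequently, a convex function with Lipschitz $p$th derivative can be minimized with $\tO(\epsilon^{-2/(3p+1)})$ Hessians and factorizations, which is the optimal iteration count of tensor methods of order $p$, and with $\cO(n^{1/3})$ gradients per Hessian. No derivative of order higher than two is evaluated. We also prove that the exponent $\frac{d-2}{3d-2}$ is optimal for the class, that $1/3$ is the optimal exponent for convex polynomials as the degree grows, and that deterministic second-order methods need $\Omega(n)$ oracle calls already on convex quartics.
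\end{abstract}

\section{Introduction}
A majorization-minimization method replaces the objective, at each iteration, by an upper bound called a \textit{surrogate}, and minimizes this bound. Necoara and Lupu \cite{NL} showed that surrogates of order $p$ give the rate $\cO(k^{-p})$ on convex problems. With acceleration, the regularized Taylor polynomial and the proximal surrogate give the rate $\cO(k^{-(3p+1)/2})$ \cite{KG,CHJJS}, which is optimal \cite{ASS}. These rates count subproblems. Each subproblem asks for the minimum of a convex function of $n$ variables that behaves like a polynomial of degree $p+1$. For $p\le3$ it is solved with one Hessian and a few gradients \cite{NesImp,NesSuper}. For $p\ge4$ the available general solvers are cutting-plane methods, which need about $n$ oracle calls. In this work we ask whether the higher rates can be obtained by the means of Newton's method, that is, by gradients, Hessians and matrix factorizations.

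\medskip
\noindent\textbf{Contributions}. We define \textit{polynomial-like} functions of degree $d$ by one affine-invariant inequality on the Hessian (Definition \ref{def:pl}). For them we propose a \textit{sampled-metric majorization-minimization} algorithm, called SMM. Put
\[
\gamma_d=\frac{d-2}{3d-2}<\frac13,
\]
and fix any $\delta>0$. Our main result, Theorem \ref{th:main}, states that \textit{SMM reaches accuracy $\epsilon$ with $\tO(1)$ Hessians and factorizations and $\tO(n^{\gamma_d+\delta})$ gradients.} The accuracy and the condition number enter only through logarithms.

\medskip
\noindent Three further results complete the picture. First, let $f$ be convex with $L_p$-Lipschitz $p$th derivative and with a minimizer within distance $R$ of the starting point. \textit{For every $p\ge2$, accuracy $\epsilon$ is reached with $\tO\big(1+(L_pR^{p+1}/\epsilon)^{2/(3p+1)}\big)$ Hessians and factorizations, and $\cO(n^{1/3})$ times as many gradients} (Theorem \ref{th:tensor}). The number of Hessians depends on $n$ only logarithmically.

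\medskip
\noindent Second, a convex polynomial of fixed degree with $N$ monomials can be minimized in $\tO(n^\omega+n^{1/3}(N+n^2))$ arithmetic operations, where $\cO(n^\omega)$ is the cost of matrix multiplication (Corollary \ref{cor:poly}). Cutting-plane methods need $\tO(n^3+nN)$.

\medskip
\noindent Finally, we prove lower bounds (Theorem \ref{th:lower}). The exponent $\gamma_d$ is optimal on polynomial-like functions, even with an oracle for all derivatives. On convex polynomials of even degree $d\ge6$, randomized second-order methods need $\Omega(n^{(d-4)/(3d+2)})$ calls. Deterministic second-order methods need $\Omega(n)$ calls on convex quartics, where SMM needs $\tO(n^{1/5+\delta})$. Thus \textit{both the randomization and a polynomial dependence of the gradient count on $n$ are necessary.}

\subsection{Related work}
\textbf{Implementable tensor methods.} Nesterov \cite{NesImp} proved that a sufficiently regularized Taylor polynomial of a convex function is convex, and solved the subproblem efficiently for $p=3$. He then showed that the third derivative is not needed, which gave second-order methods with rate $\tO(k^{-5})$ \cite{NesSuper,NesSearch}. Ahookhosh and Nesterov \cite{AN} implemented the proximal step of order $p$ with derivatives of order $2\lfloor p/2\rfloor$. For nonconvex problems, Doikov and Grapiglia \cite{DG} save one order by finite differences, at the price of a factor $n^{1/p}$. To our knowledge, for general convex functions no second-order method other than cutting planes was known to improve on $k^{-5}$ under smoothness of order $p\ge4$.

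\medskip
\noindent\textbf{Convex polynomials.} Slot, Steurer and Wiedmer \cite{SSW} bounded the norm of a minimizer, and so obtained a polynomial-time algorithm from the ellipsoid method. Fast cutting-plane methods use $\tO(n)$ gradients and $\tO(n^3)$ further operations \cite{JLSW}. Sos-convex polynomials reduce to semidefinite programming \cite{ACZ}. For quartics, the method of \cite{NesQuartic} converges linearly at a rate that depends on how well a given norm approximates the quartic form, and \cite{Bullins,DN} treat structured quartics. The exponent $\gamma_d$ is known from $\ell_d$ regression \cite{AKPS,JLS}. There the explicit data are used, and each of the $n^{\gamma_d}$ iterations solves a new linear system.

\medskip
\noindent\textbf{Techniques.} Our inner solver combines the online Newton step \cite{HAK} with minimization over low-dimensional subspaces, an idea of Nemirovski (see \cite{NZ}). Methods that learn curvature from gradients appear in \cite{LZXYF,MP}, and Gaussian smoothing produces the exponent $1/3$ in parallel optimization \cite{BJLLS}. Gaussian integration by parts for perturbed minimizers is standard \cite{Berthet}, and halving a preconditioner while adding samples to it is familiar from row sampling \cite{LMP}. The outer acceleration follows \cite{MS}, with the damping device of \cite{CHJJS}. The lower bounds use the chain function of \cite{NesImp,ASS}, hidden by random rotations as in \cite{Nem} or by Gaussian noise as in \cite{Sim}. The two new ingredients are Lemma \ref{lem:inner}, which controls curvature that changes along the trajectory, and Lemma \ref{lem:metric}, which builds a metric from Hessians at proximal points of random centers.

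\medskip
\noindent\textbf{Content}. Section \ref{sec:alg} defines the function class and the algorithm, and Section \ref{sec:conv} analyzes the algorithm. Section \ref{sec:tensor} treats functions with Lipschitz $p$th derivative. Section \ref{sec:lower} contains the lower bounds.

\subsection{Notations and preliminaries}
We work in $\R^n$ with the Euclidean norm. We write $H[v]^2=\ip{Hv}{v}$ and $\|v\|_B^2=B[v]^2$, and $P_V$ is the orthogonal projector onto a subspace $V$. A \textit{gradient call} returns the value and the gradient of the objective. A \textit{factorization} is the computation of the Cholesky factor and the inverse of an $n\times n$ matrix. Arithmetic is exact, and Gaussian variables can be sampled. The notation $a\lesssim b$ means $a\le Cb$ (for matrices, $a\preceq Cb$), and $a\asymp b$ means $a\lesssim b\lesssim a$. All constants depend only on the parameters $d,\kappa,\delta$ below, or on $p,\delta$. The notation $\tO$ also hides powers of logarithms.

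For a convex function $F$ and $\Sigma\succeq0$ we use the Bregman distance and its Gaussian average,
\[
D_x(v)=F(x+v)-F(x)-\ip{\nabla F(x)}{v},\qquad \Gamma_x(\Sigma)=\E\,D_x(\xi),\quad \xi\sim\mathcal N(0,\Sigma).
\]
We need three known facts.
\begin{itemize}
\item If $\nabla^pf$ is $L_p$-Lipschitz, $p\ge2$, and $T_p(\cdot\,;x)$ is the Taylor polynomial of $f$ at $x$, then \cite{NesImp}
\begin{equation}\label{eq:taylor}
\|\nabla^2f(y)-\nabla^2T_p(y;x)\|\le L_p\|y-x\|^{p-1}/(p-1)!.
\end{equation}
\item If a convex function varies by at most $\Delta$ on a ball of dimension at most three, the ellipsoid method minimizes it on that ball to accuracy $\zeta$ in $\cO(\log(2+\Delta/\zeta))$ gradient calls \cite{NY}.
\item If $X_1,\dots,X_m$ are independent symmetric $n\times n$ matrices with $\E X_i=0$ and $\|X_i\|\le1$, then \cite[Theorem 1.3]{Tropp}
\begin{equation}\label{eq:hoeffding}
\mathbb P\Big(\lambda_{\max}\Big(\frac1m\sum_iX_i\Big)\ge t\Big)\le n\exp(-mt^2/8).
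\end{equation}
\end{itemize}

\section{Majorization-minimization with a sampled metric}\label{sec:alg}
We study the problem $F^*=\min_{x\in\R^n}F(x)$ for the following class of functions.

\begin{definition}\label{def:pl}
Let $d\ge3$ and $\kappa\ge1$. A convex function $F\in C^2(\R^n)$ is \textit{polynomial-like} of degree $d$, with constant $\kappa$, if for all $x,v\in\R^n$ and $t\in\R$
\begin{equation}\label{eq:pl}
\nabla^2F(x+tv)\preceq\kappa\Big(\nabla^2F(x)+\max\{|t|,|t|^{d-2}\}\int_0^1\nabla^2F(x+\tau v)\,d\tau\Big).
\end{equation}
\end{definition}

\noindent The class is preserved, with the same $\kappa$, by sums, positive multiples, affine substitutions and the addition of convex quadratics. To verify \eqref{eq:pl} it suffices to show, for each line and each $w$, that $\nabla^2F(x+tv)[w]^2$ is within constant factors of a function $\psi(t)\ge0$ with
\begin{equation}\label{eq:scalar}
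\psi(t)\lesssim\psi(0)+\max\{|t|,|t|^{d-2}\}\int_0^1\psi(\tau)\,d\tau .
\end{equation}
This holds for $\psi=|q|$, where $q$ is a polynomial of degree at most $d-2$, because every coefficient of $q$ is $\cO(\int_0^1|q|)$. It also holds for $\psi(t)=\|a+tb\|^s$ with $1\le s\le d-2$, because $\|b\|^s\lesssim\int_0^1\psi$. Finally, it holds for sums of such functions.

\begin{example}\label{ex:poly}
\textit{(polynomials and powers of norms).} Every convex polynomial of degree at most $d$ is polynomial-like, and so is $\|Ax-a\|^s$ for $3\le s\le d$. The constant $\kappa$ depends only on $d$.
\end{example}

\begin{example}\label{ex:sur}
\textit{(higher-order surrogates).} Let $f$ be convex with $L_p$-Lipschitz $p$th derivative, $p\ge2$, and let $M_p\ge3pL_p$. Then the two surrogates
\[
f(y)+\frac{M_p}{(p+1)!}\|y-x\|^{p+1},\qquad T_p(y;x)+\frac{M_p}{(p+1)!}\|y-x\|^{p+1}
\]
of \cite{NL} are polynomial-like of degree $p+1$ in $y$, with $\kappa$ depending only on $p$. Indeed, fix a unit vector $w$, and put $q(y)=\nabla^2T_p(y;x)[w]^2$ and $\sigma(y)=M_p\|y-x\|^{p-1}/p!$. The second derivative of the regularizer along $w$ lies in $[\sigma,p\sigma]$. By \eqref{eq:taylor}, the number $\nabla^2f(y)[w]^2\ge0$ is within $\sigma/3$ of $q$. Hence the second derivative of either surrogate along $w$ lies between $|q|+\sigma/3$ and $|q|+(p+1)\sigma$, and \eqref{eq:scalar} applies.
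\end{example}

\noindent The next two lemmas collect the consequences of \eqref{eq:pl}. Their constants depend only on $d$ and $\kappa$. For convex polynomials, the first inequality in (i) is \cite[Lemma 5]{ACZ}.

\begin{lemma}\label{lem:breg}
Let $F$ be polynomial-like. For all $x,u,v\in\R^n$ and $t\in\R$:
\begin{enumerate}
\item[(i)] $\nabla^2F(x)[v]^2\lesssim D_x(v)$, and $\ip{\nabla F(x+v)-\nabla F(x)}{v}\lesssim D_x(v)$;
\item[(ii)] $D_x(tv)\lesssim\max\{t^2,|t|^d\}D_x(v)$, and $D_x(u+v)\lesssim D_x(u)+D_x(v)$;
\item[(iii)] $D_{x+u}(v)\lesssim D_x(u)+D_x(v)$, and $D_x(v)\lesssim D_x(u)+D_{x+u}(v)$;
\item[(iv)] $D_x(v)\lesssim\int_{1/2}^1D_{x+tu}(v)\,dt$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $H=\nabla^2F$ and $\bar H(x,v)=\int_0^1H(x+\tau v)\,d\tau$. For $\tau\in[0,\frac12]$, apply \eqref{eq:pl} at the point $x+\tau v$, in the direction $v/2$, with $t=-2\tau$. This gives $H(x)\preceq\kappa H(x+\tau v)+2\kappa\bar H(x,v)$. Averaging over $\tau$ gives $H(x)\preceq4\kappa\bar H(x,v)$, and therefore
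\begin{equation}\label{eq:remez}
H(x+tv)\lesssim(1+|t|)^{d-2}\bar H(x,v).
\end{equation}
Since $D_x(v)=\int_0^1(1-\tau)H(x+\tau v)[v]^2d\tau\ge\frac14\bar H(x,v/2)[v]^2$, we obtain
\[
H(x+tv)[v]^2\lesssim(1+|t|)^{d-2}D_x(v).
\]
This yields (i) and the first part of (ii). The second part follows from $2D_x(u+v)\le D_x(2u)+D_x(2v)$. For the first part of (iii), use (ii) and the identity
\[
D_{x+u}(v)+D_{x+u}(-v)=D_x(u+v)+D_x(u-v)-2D_x(u).
\]
Exchanging the roles of $x$ and $x+u$ gives the second part, because $D_{x+u}(-u)\lesssim D_x(u)$ by (i). Finally, \eqref{eq:remez} at $z+u/2$, in the direction $u/2$, with $t=-1$, gives $H(z)\lesssim\int_{1/2}^1H(z+tu)\,dt$. Integrating this along $z=x+\tau v$ proves (iv).
\end{proof}

\noindent In particular,
\begin{equation}\label{eq:hess}
\nabla^2F(x+u)[v]^2\lesssim D_x(u)+D_x(v),
\end{equation}
so $F$ and its first two derivatives have polynomial growth, and all Gaussian integrals below are finite. Parts (ii) and (iii) of the next lemma are analogues of the type and cotype inequalities for normed spaces.

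\begin{lemma}\label{lem:gauss}
Let $F$ be polynomial-like.
\begin{enumerate}
\item[(i)] $\Gamma_x$ is nondecreasing in the semidefinite order. Moreover, for $t\ge0$,
\begin{gather*}
\Gamma_x(t\Sigma)\lesssim\max\{t,t^{d/2}\}\Gamma_x(\Sigma),\qquad \Gamma_x(\Sigma+\Sigma')\lesssim\Gamma_x(\Sigma)+\Gamma_x(\Sigma'),\\
\Gamma_{x+u}(\Sigma)\lesssim\Gamma_x(\Sigma)+D_x(u),\qquad D_x(v)\lesssim\Gamma_x(vv^T).
\end{gather*}
\item[(ii)] $\Gamma_x(\E XX^T)\lesssim\E D_x(X)$ for every square-integrable random vector $X$.
\item[(iii)] $\sum_j\Gamma_x(\Sigma_j)\lesssim\Gamma_x(\sum_j\Sigma_j)$ for any finite number of matrices $\Sigma_j\succeq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Monotonicity is Jensen's inequality. The last bound holds because $D_x(tv)\ge D_x(v)$ for $t\ge1$. The other bounds follow from Lemma \ref{lem:breg} by taking expectations.

(ii) Let $\Sigma=\E XX^T$, let $\xi\sim\mathcal N(0,\Sigma)$ be independent of $X$, and put $\psi(t)=\Gamma_x(t\Sigma)$. By the heat equation and \eqref{eq:hess},
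\[
\psi'(t)=\tfrac12\E\,\nabla^2F(x+\sqrt t\,\xi)[X]^2\lesssim\psi(t)+\E D_x(X).
\]
Since $\psi(0)=0$, Gr\"onwall's inequality gives $\psi(1)\lesssim\E D_x(X)$.

(iii) Let $\xi_j\sim\mathcal N(0,\Sigma_j)$ be independent, and put $\Xi_j=\sum_{i<j}\xi_i$. For $t\in[\frac12,1]$, telescope $F$ along the points $x+t\Xi_j$. The linear terms have mean zero, so
\[
\Gamma_x\Big(\sum_j\Sigma_j\Big)\ge\E D_x\Big(t\sum_j\xi_j\Big)=\sum_j\E D_{x+t\Xi_j}(t\xi_j)\gtrsim\sum_j\E D_{x+t\Xi_j}(\xi_j).
\]
Integrate over $t$ and apply Lemma \ref{lem:breg}(iv).
\end{proof}

\noindent We now fix the parameters of the algorithm. We may assume $\delta\le\frac12$. By adding dummy variables with a quadratic cost, we may also assume that $n$ exceeds any fixed constant. Choose an integer $h$ such that $(\gamma_d+\frac\delta2)(\frac{3d-2}{2d}-\frac1h)>\frac{d-2}{2d}$, and put
\[
b=\lceil n^{(\gamma_d+\delta/2)/h}\rceil,\qquad T=b^h,\qquad \rho=(n/T)^{1/d},\qquad r=c_0\rho/\sqrt n .
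\]
The constant $c_0\in(0,1]$ is fixed in Lemma \ref{lem:metric}. Then
\begin{equation}\label{eq:param}
T\lesssim n^{\gamma_d+\delta/2},\quad T\le n,\quad r^2T\le1,\quad 1/r\lesssim\sqrt n,\quad rT^{3/2}/b\to\infty\ \text{ as }n\to\infty .
\end{equation}

SMM uses the proximal surrogate
\[
g_k(y;x)=F(y)+\tfrac12\|y-x\|_{B_k}^2 .
\]
The metric $B_k$ must be large enough for $g_k$ to be easy to minimize, and small enough for the step to reduce the residual by a constant factor. The number $e_k$ is an upper bound on this residual. The constants $W$ and $\Lambda$ are fixed in Lemma \ref{lem:metric}, and $K=12W$.

\begin{algorithm}[ht]
\caption{Algorithm SMM}\label{alg:smm}
Given $x_0$, $B_0\succ0$, $e_0>0$ and integers $m,k_0$, for $k\ge0$ do:
\begin{enumerate}
\item For $i=1,\dots,m$ draw $\xi_i\sim\mathcal N(0,\frac{e_k}{n}B_k^{-1})$. If $\|\xi_i\|_{B_k}^2>Ke_k$, set $H_i=0$. Otherwise minimize $g_k(\cdot\,;x_k+\xi_i)$ to accuracy $n^{-2d}e_k$, call the result $\hat y_i$, and set $H_i=\nabla^2F(\hat y_i)$.
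\item Set $B_{k+1}=\frac12B_k+\frac{\kappa W}{m}\sum_{i=1}^mH_i$.
\item If $k<k_0$, set $x_{k+1}=x_k$ and $e_{k+1}=e_k$. Otherwise let $x_{k+1}$ minimize $g_k(\cdot\,;x_k)$ to accuracy $n^{-2d}e_k$, and set $e_{k+1}=(1-\frac1{4\Lambda})e_k$.
\end{enumerate}
\end{algorithm}

The subproblems are solved by repeated runs of Algorithm \ref{alg:inner}, starting from $x_k$. That algorithm uses no Hessians. For an integer $t\ge1$, let $\pi(t)$ be obtained from $t$ by replacing its lowest nonzero digit in base $b$ by zero. The constant $C_1$ is fixed in the proof of Lemma \ref{lem:inner}.

\begin{algorithm}[ht]
\caption{Inner solver for a function $\varphi$}\label{alg:inner}
Given $y_0$, $B\succ0$ and $e>0$, set $z_0=y_0$, $S_0=B$, $\eta=12/T$, $\beta=\eta/C_1$ and $\zeta=n^{-4d}$. For $t=0,\dots,T-1$ do:
\begin{enumerate}
\item Set $s_t=\nabla\varphi(y_t)$, \ $S_{t+1}=S_t+\frac\beta e s_ts_t^T$, \ $z_{t+1}=z_t-\eta S_{t+1}^{-1}s_t$.
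\item In the affine hull $\cA_t$ of $y_t,\ y_{\pi(t+1)},\ z_t,\ z_{t+1}$, find $y_{t+1}$ such that
\[
\varphi(y_{t+1})\le\min\Big\{\varphi(y_t),\ \min_{\cA_t}\varphi+\zeta e\Big\}.
\]
\end{enumerate}
\end{algorithm}

\section{Convergence analysis of SMM}\label{sec:conv}
For $B\succ0$ put
\[
\cC(B)=\{\Sigma:\ 0\preceq\Sigma\preceq B^{-1},\ \operatorname{rank}\Sigma\le T\}.
\]
Both algorithms are invariant under linear changes of variables and scaling of the objective. In the proofs of the next two lemmas we may therefore assume $B=I$ and $e=1$.

\subsection{Convergence of the inner solver}
In this subsection $D$ and $\Gamma$ refer to $\varphi$.

\begin{lemma}\label{lem:inner}
Let $\varphi$ be polynomial-like with $\nabla^2\varphi\succeq B$, minimizer $y^*$ and minimum $\varphi^*$. Assume that $\varphi(y_0)-\varphi^*\le e$ and that, for a fixed constant $K_1$,
\begin{equation}\label{eq:fat}
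\Gamma_{y^*}(er^2\Sigma)\le K_1e\qquad\forall\,\Sigma\in\cC(B).
\end{equation}
Then, for large $n$, Algorithm \ref{alg:inner} returns $y_T$ with $\varphi(y_T)-\varphi^*\le e/2$. It uses $\cO(T\log n)$ gradient calls and, given $B^{-1}$, $\cO(n^2)$ operations per call.
\end{lemma}

\begin{proof}
The values $\varphi(y_t)$ are nonincreasing, so $\|y_t-y^*\|^2\le2$. For a unit vector $w$, assumption \eqref{eq:fat} gives $D_{y^*}(rw)\lesssim1$. By Lemma \ref{lem:breg}(ii),(iii),
\begin{equation}\label{eq:crude}
D_{y^*}(v)+D_{y_t}(v)\lesssim(1+\sqrt n\|v\|)^d\qquad\forall v .
\end{equation}
The minimizer of $\varphi$ on $\cA_t$ is within distance $3$ of $y_t$, and $\varphi$ varies by $\cO(n^{d/2})$ on the ball of that radius. Since $\dim\cA_t\le3$, the ellipsoid method performs Step 2 in $\cO(\log n)$ calls. The matrix $S_t^{-1}$ is updated by the Sherman--Morrison formula. This proves the cost bound.

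Suppose, for a contradiction, that $\varphi(y_T)-\varphi^*>\frac12$. Define
\[
u_t=\sqrt\beta\,S_{t+1}^{-1}s_t,\qquad q_t=\sqrt\beta\,\ip{s_t}{u_t},\qquad a_t=\ip{s_t}{z_t-y^*}.
\]
The Sherman--Morrison formula gives $u_tu_t^T\preceq S_t^{-1}-S_{t+1}^{-1}$. Hence
\begin{equation}\label{eq:sumu}
\sum_{t<T}u_tu_t^T\in\cC(I).
\end{equation}

\textit{Step 1: the numbers $q_t$ are large on average.} We have $\|z_{t+1}-z_t\|=\eta\|u_t\|/\sqrt\beta\lesssim1$. So $w_t=z_t-y_t$ has norm $\cO(n)$, and $D_{y_t}(w_t)\lesssim n^{3d/2}$ by \eqref{eq:crude}. For $t\ge1$ the line $y_t+\R w_t$ lies in $\cA_{t-1}$. Thus, for $|\tau|\le1$,
\[
-\tau\ip{s_t}{w_t}\le\zeta+D_{y_t}(\tau w_t)\lesssim\zeta+\tau^2n^{3d/2}.
\]
Taking $\tau=\pm\sqrt\zeta$ gives $|\ip{s_t}{w_t}|\le\frac16$ for large $n$. For $t=0$ we have $w_0=0$. By convexity and Lemma \ref{lem:breg}(i), $\frac12\le\ip{s_t}{y_t-y^*}\lesssim1$. Therefore $\frac13\le a_t\le C_1$ for a constant $C_1=C_1(d,\kappa)$, which we take as the constant in the algorithm. Then $\beta a_t^2\le\eta a_t$, and
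\[
\|z_{t+1}-y^*\|_{S_{t+1}}^2-\|z_t-y^*\|_{S_t}^2=\beta a_t^2-2\eta a_t+\frac{\eta^2}{\beta}q_t\le-\frac\eta3+\eta C_1q_t .
\]
Summing, and using $\eta T=12$ and $\|z_0-y^*\|^2\le2$, we get $\sum_tq_t\ge T/(6C_1)$.

The vector $u_t$ is parallel to $z_{t+1}-z_t$, so $y_t-ru_t\in\cA_t$. Hence
\[
\varphi(y_{t+1})-\zeta\le\varphi(y_t)-rq_t/\sqrt\beta+D_{y_t}(-ru_t).
\]
Summing once more, with $\beta\asymp1/T$, we obtain
\begin{equation}\label{eq:large}
rT^{3/2}\lesssim1+\sum_{t<T}D_{y_t}(-ru_t).
\end{equation}

\textit{Step 2: the sum in \eqref{eq:large} is $\cO(b)$.} Its terms have different base points, and we move them to $y_0$ one digit at a time. Let $1\le t<T$, $i=\pi(t)$ and $w=(y_t-y_i)/2$. The midpoint $\bar y=y_i+w$ lies in $\cA_{t-1}$, so $\varphi(\bar y)\ge\varphi(y_t)-\zeta$. By Lemma \ref{lem:breg}(ii),(iii),
\begin{equation}\label{eq:anchor}
\begin{split}
D_{y_i}(y_t-y_i)&\lesssim D_{\bar y}(w)+D_{\bar y}(-w)=\varphi(y_i)+\varphi(y_t)-2\varphi(\bar y)\\
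&\le\varphi(y_i)-\varphi(y_t)+2\zeta .
\end{split}
\end{equation}
For $0\le l\le h$ and multiples $i<T$ of $b^l$, put
\[
\Sigma_{i,l}=r^2\sum_{t=i}^{i+b^l-1}u_tu_t^T,\qquad\Psi_l=\sum_i\Gamma_{y_i}(\Sigma_{i,l}).
\]
Fix $l\ge1$ and such an $i$, and let $i_j=i+jb^{l-1}$ for $0\le j<b$. Then $\pi(i_j)=i$ for $j\ge1$, and $\sum_j\Sigma_{i_j,l-1}=\Sigma_{i,l}$. Lemma \ref{lem:gauss}(i),(iii), inequality \eqref{eq:anchor} and monotonicity give
\begin{align*}
\sum_j\Gamma_{y_{i_j}}(\Sigma_{i_j,l-1})&\lesssim\sum_j\Big(\Gamma_{y_i}(\Sigma_{i_j,l-1})+D_{y_i}(y_{i_j}-y_i)\Big)\\
&\lesssim\Gamma_{y_i}(\Sigma_{i,l})+b\big(\varphi(y_i)-\varphi(y_{i+b^l})+\zeta\big).
\end{align*}
Summing over $i$, we get $\Psi_{l-1}\lesssim\Psi_l+b$. By \eqref{eq:sumu} and \eqref{eq:fat},
\[
\Psi_h\lesssim\Gamma_{y^*}(\Sigma_{0,h})+\varphi(y_0)-\varphi^*\lesssim1 .
\]
Since $h$ is a constant, $\sum_tD_{y_t}(-ru_t)\lesssim\Psi_0\lesssim b$. Now \eqref{eq:large} gives $rT^{3/2}\lesssim b$, which contradicts \eqref{eq:param} for large $n$.
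\end{proof}

\noindent By Lemma \ref{lem:gauss}(i), condition \eqref{eq:fat} at the level $e$ implies the same condition at all smaller levels, with one common constant. The algorithm can therefore be restarted with $e/2,e/4,\dots$ and the same matrix $B$.

\subsection{The sampled metric}
From now on $D$ and $\Gamma$ refer to $F$, and $x^*$ is a minimizer of $F$. We call a pair $(B,e)$ \textit{admissible} if
\[
\Gamma_{x^*}(er^2\Sigma)\le e\qquad\forall\,\Sigma\in\cC(B).
\]
The next lemma shows that admissibility survives the halving of $B_k$. The sampled Hessians restore the metric in the directions where $F$ is curved, and the other directions need no restoring.

\begin{lemma}\label{lem:metric}
There are constants $c_0\in(0,1]$, $W\ge4$ and $\Lambda\ge4$ with the following property. If $F$ is polynomial-like, $(B_k,e_k)$ is admissible and $F(x_k)-F^*\le e_k$, then:
\begin{enumerate}
\item[(a)] each subproblem of iteration $k$ is solved by $\cO(\log n)$ runs of Algorithm \ref{alg:inner};
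\item[(b)] if $D_{x^*}(v)\le e_k$, then $\|v\|_{B_{k+1}}^2\le\frac12\|v\|_{B_k}^2+\frac\Lambda4e_k$;
\item[(c)] with probability at least $1-n\exp(-m/(8K^2))$, the pair $(B_{k+1},e)$ is admissible for all $e\in[e_k/2,e_k]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y(\xi)$ be the exact minimizer of $g_k(\cdot\,;x_k+\xi)$. Since $F\le g_k$, comparison with the point $x_k$ gives
\begin{equation}\label{eq:Y}
F(Y(\xi))-F^*\le1+\tfrac12\|\xi\|^2 .
\end{equation}

(a) Let $\|\xi\|^2\le K$, $\varphi=g_k(\cdot\,;x_k+\xi)$ and $\bar e=1+K/2$. Then $\varphi(x_k)-\min\varphi\le\bar e$. For $\Sigma\in\cC(I)$, the Gaussian average in \eqref{eq:fat} equals $\Gamma_{Y(\xi)}(\bar er^2\Sigma)+\frac12\bar er^2\operatorname{tr}\Sigma$. It is $\cO(1)$ by admissibility, \eqref{eq:Y}, \eqref{eq:param} and Lemma \ref{lem:gauss}(i). So Lemma \ref{lem:inner} applies, with restarts.

(b) As in \eqref{eq:Y}, $F(\hat y_i)-F^*\le2+K/2$. By \eqref{eq:hess}, $H_i[v]^2\lesssim1$ whenever $D_{x^*}(v)\le1$. This proves (b) for a large $\Lambda$, chosen after $W$.

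(c) The optimality condition is $\nabla F(Y)+Y=x_k+\xi$. So $Y$ is continuously differentiable, with Jacobian $(I+\nabla^2F(Y))^{-1}$. Put
\[
J=\E\,\big(I+\nabla^2F(Y(\xi))\big)^{-1},\qquad\xi\sim\mathcal N(0,I/n),
\]
so that $0\prec J\preceq I$. Let $\Pi$ be the spectral projector of $J$ for the eigenvalues at least $\frac12$, and let $\Pi'=I-\Pi$.

\textit{Step 1: $F$ grows slowly on the range of $\Pi$.} Let $V$ be a subspace of this range with $\dim V\le T$. We claim that
\begin{equation}\label{eq:flat}
\Gamma_{x^*}(\rho^2P_V/n)\le C(d,\kappa).
\end{equation}
Put $U=J^{-1}V$, which also lies in the range of $\Pi$, and
\[
\xi_U=P_U\xi,\qquad Y'=Y(\xi-\xi_U),\qquad X=Y(\xi)-Y'.
\]
The point $Y'$ is independent of $\xi_U$. Gaussian integration by parts gives $\E X\xi_U^T=JP_U/n$. For any $w$, apply the Cauchy--Schwarz inequality to $\ip wX$ and $\ip{P_UJw}{\xi_U}$. This yields $\E\ip wX^2\ge\|P_UJw\|^2/n$. Since $J$ maps $U$ onto $V$ and $\|Ju\|\ge\|u\|/2$ on $U$,
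\begin{equation}\label{eq:cov}
\E XX^T\succeq JP_UJ/n\succeq P_V/(4n).
\end{equation}
Subtracting the two optimality conditions, we get
\[
D_{Y'}(X)\le\ip{\nabla F(Y'+X)-\nabla F(Y')}{X}=\ip{\xi_U}{X}-\|X\|^2\le\|\xi_U\|^2 .
\]
By Lemma \ref{lem:breg}(ii),(iii) and \eqref{eq:Y},
\[
\E D_{x^*}(\rho X)\lesssim\rho^d\,\E\|\xi_U\|^2+1+\E\|\xi\|^2\le\rho^dT/n+2=3 .
\]
Now \eqref{eq:flat} follows from \eqref{eq:cov} and Lemma \ref{lem:gauss}(i),(ii).

\textit{Step 2: the Hessians cover the range of $\Pi'$.} Let $N_i=I-(I+\nabla^2F(Y(\xi_i)))^{-1}$ if $\|\xi_i\|^2\le K$, and $N_i=0$ otherwise. Then $0\preceq N_i\preceq I$. By Markov's inequality, $\E N_i\succeq I-J-I/K$. By \eqref{eq:hoeffding}, with the probability stated in (c),
\[
\frac1m\sum_iN_i\succeq I-J-\frac2KI\succeq\frac12\Pi'-\frac2KI .
\]
Consider a sample with $\|\xi_i\|^2\le K$. By strong convexity, $Y(\xi_i)=\hat y_i+tv$ with $\|v\|=1$ and $0\le t\le2n^{-d}$. Admissibility gives $D_{x^*}(w)\lesssim n^{d/2}$ for $\|w\|\le1$, as in \eqref{eq:crude}. So $\nabla^2F\lesssim n^{d/2}I$ on the segment $[\hat y_i,\hat y_i+v]$, by \eqref{eq:hess} and Lemma \ref{lem:breg}(ii). For large $n$, inequality \eqref{eq:pl} then yields
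\[
N_i\preceq\nabla^2F(Y(\xi_i))\preceq\kappa H_i+I/K .
\]
The bound $N_i\preceq\kappa H_i+I/K$ is trivial for the other samples. Since $K=12W$, we conclude that
\[
B_{k+1}\succeq\frac12I+W\Big(\frac12\Pi'-\frac3KI\Big)=\frac14I+\frac W2\Pi' .
\]

\textit{Step 3: admissibility.} Let $\Sigma\in\cC(B_{k+1})$, so that $\Sigma\preceq4\Pi+\frac2W\Pi'$. Let $V$ and $V'$ be the ranges of $\Pi\Sigma\Pi$ and $\Pi'\Sigma\Pi'$. Both have dimension at most $T$, and
\[
\Sigma\preceq2\Pi\Sigma\Pi+2\Pi'\Sigma\Pi'\preceq8P_V+\frac4WP_{V'} .
\]
Use \eqref{eq:flat} for $V$, the admissibility of $(B_k,e_k)$ for $V'$, and Lemma \ref{lem:gauss}(i). We obtain
\[
\Gamma_{x^*}(r^2\Sigma)\le C'(d,\kappa)\,(c_0^2+1/W),
\]
where $C'$ does not depend on $c_0$ or $W$. Fix these two constants so that the right side is at most $\frac12$. Then $\Gamma_{x^*}(er^2\Sigma)\le\frac12\le e$ for all $e\in[\frac12,1]$.
\end{proof}

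\subsection{Global linear convergence of SMM}
We can now prove the main result. Below, $C_0\ge1$ and $C_2$ are sufficiently large constants.

\begin{theorem}\label{th:main}
Let $F$ be polynomial-like of degree $d$, with $\nabla^2F\succeq\mu I\succ0$ on $\R^n$. Assume that $\|x_0-x^*\|\le R$ and that $\nabla^2F\preceq MI$ on the ball of radius $R$ around $x^*$. Let $\epsilon>0$, $\alpha\in(0,\frac12)$ and $\ell=\log(2+M/\mu+MR^2/\epsilon)$. Run SMM with
\[
e_0=MR^2/2,\qquad B_0=C_0MI,\qquad k_0=\lceil\log_2(C_0M/\mu)\rceil,\qquad m=\lceil C_2\log(n\ell/\alpha)\rceil .
\]
Then, with probability at least $1-\alpha$, it finds $x$ with $F(x)-F^*\le\epsilon$ using
\[
\cO(\ell)\ \text{factorizations},\qquad\cO\big(\ell\log\tfrac{n\ell}\alpha\big)\ \text{Hessians},\qquad\cO\big(n^{\gamma_d+\delta}\,\ell\log\tfrac{n\ell}\alpha\big)\ \text{gradient calls},
\]
and $\cO(n^2)$ further operations per oracle call.
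\end{theorem}

\begin{proof}
Clearly $F(x_0)-F^*\le e_0$. To check that $(B_0,e_0)$ is admissible, take $\Sigma\in\cC(B_0)$ and a $T$-dimensional subspace $V$ containing its range. Let $X$ be uniform on the sphere in $V$ with $\|X\|^2=e_0r^2T/(C_0M)\le R^2$. Then $\E XX^T\succeq e_0r^2\Sigma$ and $D_{x^*}(X)\le e_0/C_0$. By Lemma \ref{lem:gauss}(ii), the pair is admissible if $C_0$ is large.

We have $e_k\le\epsilon$ after $\cO(\ell)$ iterations. By the choice of $m$, the probability that one of the applications of Lemma \ref{lem:metric}(c) below fails is at most $\alpha$. Assume that none fails. We show by induction that $(B_k,e_k)$ is admissible, that $F(x_k)-F^*\le e_k$, and that for $k\ge k_0$
\begin{equation}\label{eq:diam}
D_{x^*}(v)\le e_k\quad\Longrightarrow\quad\|v\|_{B_k}^2\le\Lambda e_k .
\end{equation}
Admissibility propagates by Lemma \ref{lem:metric}(c), because $e_k\ge e_{k+1}\ge\frac34e_k$. Up to iteration $k_0$, the point $x_k$ and the level $e_k$ do not change. If $D_{x^*}(v)\le e_0$, then $\|v\|_{B_0}^2\le2C_0Me_0/\mu$. Iterating Lemma \ref{lem:metric}(b) gives $\|v\|_{B_{k_0}}^2\le2e_0+\Lambda e_0/2\le\Lambda e_0$. This is \eqref{eq:diam} for $k=k_0$.

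Now let $k\ge k_0$. If $D_{x^*}(v)\le e_{k+1}$, the same lemma gives $\|v\|_{B_{k+1}}^2\le\frac34\Lambda e_k\le\Lambda e_{k+1}$. Moreover, \eqref{eq:diam} applies to $v=x_k-x^*$. Evaluating the surrogate at $x_k-v/\Lambda$, we get
\[
F(x_{k+1})-F^*\le g_k(x_{k+1};x_k)-F^*\le\Big(1-\frac1\Lambda\Big)e_k+\frac{e_k}{2\Lambda}+n^{-2d}e_k\le e_{k+1}.
\]
This completes the induction. Each iteration uses one factorization, at most $m$ Hessians and $\cO(mT\log^2n)$ gradient calls. Finally, $T\log^2n\lesssim n^{\gamma_d+\delta}$.
\end{proof}

\noindent Strong convexity is not a restriction, because $\mu$ enters only through a logarithm. In particular, the following argument applies to both surrogates of Example \ref{ex:sur}, as well as to polynomials.

\begin{corollary}\label{cor:poly}
Let $P$ be a convex polynomial of degree at most $d$ with $N$ monomials. Assume that it has a minimizer within distance $R$ of $x_0$, and that $\nabla^2P\preceq MI$ within distance $2R$ of $x_0$. Then a point with $P(x)-\min P\le\epsilon$ can be found, with probability at least $1-\alpha$, in
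\[
\tO\big(n^\omega+n^{\gamma_d+\delta}(N+n^2)\big)
\]
arithmetic operations. The hidden logarithms are those of $n$, $1/\alpha$ and $2+MR^2/\epsilon$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{th:main}, with accuracy $\epsilon/2$, to $P(x)+\frac{\epsilon}{2R^2}\|x-x_0\|^2$. The minimizer of this function is within distance $R$ of $x_0$. A gradient or a Hessian costs $\cO(N+n^2)$ operations, and a factorization costs $\cO(n^\omega)$.
\end{proof}

\noindent For rational coefficients, $\log R$ and hence $\log M$ are polynomially bounded in the input size \cite{SSW}.

\section{Convex functions with Lipschitz $p$th derivative}\label{sec:tensor}
In this section $f$ is convex, $\nabla^pf$ is $L_p$-Lipschitz with $p\ge2$, and $x^*$ is a minimizer of $f$. We assume that $\|x_0-x^*\|\le R$ and that $\nabla^2f\preceq MI$ within distance $9R$ of $x_0$. Put
\begin{gather*}
Q=\big\lceil(1+9L_pR^{p+1}/\epsilon)^{\frac2{3p+1}}\big\rceil,\qquad N=\lceil10Q\log(3+2MR^2/\epsilon)\rceil,\\
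\nu=\frac{3L_p}{(p-1)!},\qquad\zeta=\frac{\epsilon}{3RN}.
\end{gather*}
Algorithm \ref{alg:outer} is a version of the accelerated scheme of \cite{MS,CHJJS}. We include its short analysis because our subproblems carry an extra quadratic term and are solved with an absolute error.

\begin{algorithm}[ht]
\caption{Accelerated majorization-minimization of order $p$}\label{alg:outer}
Set $z_0=x_0$ and $A_0=2/M$. For $k=0,\dots,N$, while $A_k<3R^2/\epsilon$, do:
\begin{enumerate}
\item Set $\lambda_k=Q^2/A_k$. Let $a_k>0$ solve $2\lambda_ka_k^2=A_k+a_k$. Set $A_k'=A_k+a_k$ and $w_k=(A_kx_k+a_kz_k)/A_k'$.
\item Use SMM to find $y_k$ with $\|\nabla F_k(y_k)\|\le\zeta$, where
\[
F_k(y)=f(y)+\frac{\lambda_k}2\|y-w_k\|^2+\frac{\nu}{p+1}\|y-w_k\|^{p+1}.
\]
\item Set $\bar\lambda_k=\lambda_k+\nu\|y_k-w_k\|^{p-1}$, $\theta_k=\min\{1,2\lambda_k/\bar\lambda_k\}$, $A_{k+1}=A_k+\theta_ka_k$, and
\[
x_{k+1}=\frac{(1-\theta_k)A_kx_k+\theta_kA_k'y_k}{A_{k+1}},\qquad z_{k+1}=z_k-\theta_ka_k\nabla f(y_k).
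\]
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{th:tensor}
With probability at least $1-\alpha$, Algorithm \ref{alg:outer} returns $x$ with $f(x)-f(x^*)\le\epsilon$. It uses $\tO(Q)$ Hessians and factorizations, $\tO(n^{\frac{p-1}{3p+1}+\delta}Q)$ gradient calls, and $\cO(n^2)$ further operations per call. The hidden logarithms are those of $n$, $1/\alpha$ and $2+(MR^2+L_pR^{p+1})/\epsilon$.
\end{theorem}

\begin{proof}
First suppose that Step 2 always succeeds. Define
\[
\Phi_k=A_k(f(x_k)-f(x^*))+\tfrac12\|z_k-x^*\|^2,
\]
so that $\Phi_0\le\frac32R^2$. We drop the index $k$ and write $s=\nabla f(y)$ and $v=y-w$. The equation for $a$ implies $A/(2Q)\le a\le A$. By convexity,
\[
A'f(y)\le Af(x)+af(x^*)+A'\ip sv+a\ip s{z-x^*}.
\]
Multiply this by $\theta$, add $(1-\theta)Af(x)$ to both sides, and expand $\|z_{k+1}-x^*\|^2$. Since $\theta a^2\le A'/\bar\lambda$, we obtain
\begin{equation}\label{eq:pot}
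\begin{split}
\Phi_{k+1}-\Phi_k&\le\theta A'\Big(\ip sv+\frac{\|s\|^2}{2\bar\lambda}\Big)=\frac{\theta A'}{2\bar\lambda}\big(\|s+\bar\lambda v\|^2-\bar\lambda^2\|v\|^2\big)\\
&\le\frac{R^2}{N^2}-\frac{Q^2}2\|v\|^2 .
\end{split}
\end{equation}
The last step uses $s+\bar\lambda v=\nabla F_k(y)$, $\theta\bar\lambda\ge\lambda$ and $A\zeta\le R/N$. Thus $\Phi_k\le\frac52R^2$ for $k\le N$, and the output is $\epsilon$-optimal once $A_k\ge3R^2/\epsilon$.

We count the iterations among the first $N$. Put $\varrho=RQ^{-3/2}$. By the choice of $Q$,
\[
\lambda_k\ge Q^2\epsilon/(3R^2)\ge\nu\varrho^{p-1}.
\]
So $\theta_k<1$ implies $\|v\|>\varrho$, and then the negative term in \eqref{eq:pot} is at least $R^2/(2Q)$ in size. Hence there are at most $5Q$ such iterations. Each iteration with $\theta_k=1$ multiplies $A_k$ by at least $1+1/(2Q)$, so there are at most $1+3Q\log(3+2MR^2/\epsilon)$ of those. The total is less than $N$. Therefore the method stops with $A_k\ge3R^2/\epsilon$.

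It remains to implement Step 2. Let $y_k^*$ minimize $F_k$. The vector $\nabla f(y_k^*)$ is a positive multiple of $w_k-y_k^*$, so $\ip{w_k-y_k^*}{y_k^*-x^*}\ge0$. Hence both $\|y_k^*-x^*\|$ and $\|y_k^*-w_k\|$ are at most $\|w_k-x^*\|$. Also, $\|y_k-y_k^*\|\le\zeta/\lambda_k\le R/N$ and $\|z_k-x^*\|\le3R$. By induction, $x_k$ and $w_k$ are within $3R+kR/N\le4R$ of $x^*$.

The function $F_k$ is $\lambda_k$-strongly convex, and it is polynomial-like of degree $p+1$ by Example \ref{ex:sur}. On the ball of radius $4R$ around $y_k^*$, its Hessian is bounded by $M'=M+\lambda_k+p\nu(8R)^{p-1}$. Apply Theorem \ref{th:main} from the point $w_k$, with radius $4R$, accuracy $\lambda_k\zeta^2/(2M'^2)$ and failure probability $\alpha/N$. The result is within $\zeta/M'\le R$ of $y_k^*$, so $\|\nabla F_k(y_k)\|\le\zeta$. Since $\epsilon/(3R^2)\le\lambda_k\le Q^2M/2$, all logarithms are of the stated kind. Finally, $\gamma_{p+1}=\frac{p-1}{3p+1}$.
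\end{proof}

\noindent Note that $Q$ is, up to a constant, the optimal number of calls to an oracle of order $p$ \cite{ASS,KG,CHJJS}. For example, $\tO(\epsilon^{-1/8})$ Hessians suffice for $p=5$, and $\tO(\epsilon^{-1/11})$ for $p=7$. For $p\le3$ the methods of \cite{CHJJS,NesSearch} need no extra factor in the gradient count. For fixed $n$ and very small $\epsilon$, cutting planes remain preferable.

\section{Lower complexity bounds}\label{sec:lower}
We call an oracle \textit{local} if its answer depends only on the restriction of $F$ to an arbitrarily small neighborhood of the query point. This includes oracles for derivatives of any order. A second-order oracle returns the value, the gradient and the Hessian. In the instances below, $x_0=0$ and the quantities $R$, $M$ and $1/\mu$ are polynomially bounded in $n$. Thus Theorem \ref{th:main} applies to them with $\ell=\cO(\log n)$.

\begin{theorem}\label{th:lower}
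Finding $x$ with $F(x)-F^*\le1$, with probability at least $\frac12$, requires in the worst case:
\begin{enumerate}
\item[(a)] $\Omega((n/\log n)^{\gamma_d})$ calls to any local oracle, for randomized methods on polynomial-like functions of degree $d\ge3$, with a constant $\kappa=\kappa(d)$;
\item[(b)] $\Omega(n^{(d-4)/(3d+2)})$ second-order calls, for randomized methods on convex polynomials of even degree $d\ge6$;
\item[(c)] $\Omega(n)$ second-order calls, for deterministic methods on convex quartic polynomials.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $k\le n/2$ be a large multiple of $8$, and let $j=k/8$. Take orthonormal vectors $v_1,\dots,v_k$, and put $v_{k+1}=0$ and $u_i=v_i-v_{i+1}$. Define
\begin{gather*}
\varrho=k^{3/2},\qquad\mu_0=2^{-d}k\varrho^{-d}/12,\qquad\chi(x)=(\varrho^2+\|x\|^2)^{1/2},\\
F_0(x)=-\ip{v_1}x+\sum_{i=1}^k|\ip{u_i}x|^d+\mu_0\chi(x)^d .
\end{gather*}
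We call the terms of the sum \textit{links}. The function $F_0$ is polynomial-like by Example \ref{ex:poly}, and $\nabla^2F_0\succeq d\mu_0\chi^{d-2}I$. Each instance $F$ will satisfy
\begin{equation}\label{eq:close}
|F-F_0|\le\tfrac12\mu_0\chi^d,\qquad\|\nabla^2F-\nabla^2F_0\|\le\mu_0\chi^{d-2}.
\end{equation}
So $F$ is strongly convex and polynomial-like. At the point $\sum_i\frac{k+1-i}2v_i$, whose norm is at most $\varrho$, we have $F\le-\frac k2+\frac k8+\frac k8=-\frac k4$. On the other hand, $v_1=v_i+\sum_{l<i}u_l$ and $|t|^d-t\ge-1$, so
\[
F(x)\ge-\ip{v_i}x-i+\tfrac12\mu_0\chi(x)^d\qquad(i\le k+1).
\]
With $i=k+1$, this shows that $\|x^*\|\lesssim\varrho$. With $i=j$, using $\chi\ge\varrho$ and $\mu_0\varrho^d\ge2$, it shows that
\begin{equation}\label{eq:fail}
|\ip{v_j}x|\le\chi(x)/\varrho\quad\Longrightarrow\quad F(x)-F^*\ge k/8>1 .
\end{equation}
Consider a method that makes $j-2$ queries $x^1,\dots,x^{j-2}$ and outputs $x^{j-1}$. In each case we show that the output satisfies the premise of \eqref{eq:fail}, with probability greater than $\frac12$ in the randomized cases. In (a) and (b) the $v_i$ form a uniformly random orthonormal frame. We condition on the random seed of the method throughout.

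\medskip
(a) Put $a=(32\log n/n)^{1/2}$ and $\tau(x)=a\chi(x)$, and take $k\asymp(n/\log n)^{\gamma_d}$ with a small constant. Then $ka^2\le1$, $a\le1/\varrho$, and $a^{d-2}/\mu_0$ is as small as we wish. Let $\phi:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Define
\[
\psi(t,\tau)=|t|^d\phi(t/\tau),\qquad F(x)=F_0(x)-\sum_i\psi(\ip{u_i}x,\tau(x)).
\]
By homogeneity, the derivatives of $\psi$ of order $l\le2$ are $\cO(\tau^{d-l})$. Moreover, $\sum_iu_iu_i^T\preceq4I$, $\|\nabla\tau\|\le a$ and $\|\nabla^2\tau\|\le a^2/\tau$. Hence
\[
|F-F_0|\lesssim k\tau^d\le a^{d-2}\chi^d,\qquad\|\nabla^2F-\nabla^2F_0\|\lesssim(1+ka^2)\tau^{d-2}\lesssim a^{d-2}\chi^{d-2},
\]
and \eqref{eq:close} holds. In $F$, link $i$ vanishes wherever $|\ip{u_i}x|\le\tau(x)$.

Consider the ideal run in which query $t$ is answered with all links $i>t$ deleted. In this run $x^t$ depends only on $v_1,\dots,v_t$. Given these vectors, each $v_i$ with $i>t$ is uniform on a unit sphere in a space of dimension at least $n/2$. Therefore
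\[
\mathbb P\big(|\ip{v_i}{x^t}|\ge\tau(x^t)/2\big)\le2\exp(-na^2/16)=2n^{-2}.
\]
With probability $1-o(1)$, none of these events occurs. Then the links $i>t$ vanish near $x^t$, so the ideal run is the real run, and $|\ip{v_j}{x^{j-1}}|\le\chi(x^{j-1})/\varrho$.

\medskip
(b) Let $Z$ be a Gaussian symmetric tensor of order $d$, with covariance $\sigma^2I$ for the Frobenius inner product. Here $\sigma=c\mu_0/\sqrt n$ with a small constant $c$. Put $F(x)=F_0(x)+\ip Z{x^{\otimes d}}$. By the usual net argument, the operator norm of $Z$ is $\cO(\sigma\sqrt n)$ with probability at least $0.9$. On this event \eqref{eq:close} holds, and $F$ is a convex polynomial.

Reveal $v_1$ to the method, and put $U_t=\sum_{i\le t}u_i^{\otimes d}$. Let $\mathcal T(x)$ be the space of symmetric tensors that represent the forms $\ip x\cdot^{d-2}q(\cdot)$ with $q$ a quadratic form. The second-order answer at $x$ is determined by the projection of $U_k+Z$ onto $\mathcal T(x)$. Let $\Pi_t$ be the projector onto the orthogonal complement of $\sum_{l<t}\mathcal T(x^l)$ in $\sum_{l\le t}\mathcal T(x^l)$. Its rank is at most $n^2$. We may assume that the $t$th answer is $\Pi_t(U_k+Z)$, since this only helps the method. In the ideal run we answer $\Pi_t(U_t+Z)$ instead.

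Given the frame and the earlier answers, both answers are Gaussian with covariance $\sigma^2\Pi_t$. By the chain rule, the Kullback--Leibler divergence of the ideal run from the real run is
\[
\mathrm{KL}=\frac1{2\sigma^2}\sum_t\E\|\Pi_t(U_k-U_t)\|^2,
\]
where the expectation refers to the ideal run. In that run, $\Pi_t$ depends only on $Z$ and $v_1,\dots,v_t$. Given these, each $u_i$ with $i>t$ is uniform on a sphere of radius at most $\sqrt2$ in a subspace $E$ with $\dim E\ge n/2$.

Let $S$ be a tensor of unit Frobenius norm in the range of $\Pi_t$. The partial derivatives of any fixed order of $\ip x\cdot^{d-2}q$ span a space of dimension at most $n+2$. So every matrix flattening of $S$, and of its restriction $S_E$ to $E$, has rank at most $k(n+2)$. The $l$-fold partial trace $\operatorname{tr}^lS_E$ has Frobenius norm at most the nuclear norm of the flattening with $l$ row indices. Hence $\|\operatorname{tr}^lS_E\|^2\lesssim kn$. For a standard Gaussian $\xi$ in $E$, the Hermite expansion gives
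\[
\E\ip S{\xi^{\otimes d}}^2\lesssim\sum_{l=0}^{d/2}\|\operatorname{tr}^lS_E\|^2\lesssim kn .
\]
Since $\E\|\xi\|^{2d}\ge(n/2)^d$, it follows that $\E\ip S{u_i^{\otimes d}}^2\lesssim kn^{1-d}$. Summing over an orthonormal basis gives $\E\|\Pi_tu_i^{\otimes d}\|^2\lesssim kn^{3-d}$. Therefore
\[
\mathrm{KL}\lesssim k^4n^{3-d}/\sigma^2\asymp k^{3d+2}n^{4-d}.
\]
Take $k\asymp n^{(d-4)/(3d+2)}$ with a small constant. By Pinsker's inequality, the two runs are within $0.1$ in total variation. In the ideal run, Chebyshev's inequality shows that the premise of \eqref{eq:fail} fails for $x^{j-1}$ with probability at most $2k^3/n=o(1)$. So, with probability at least $0.8-o(1)$, the real instance satisfies \eqref{eq:close} and the method fails on it.

\medskip
(c) This is the resisting oracle of \cite{ASS}. Take $d=4$, $F=F_0$ and $k\asymp n$. Choose $v_i$ orthogonal to $v_1,\dots,v_{i-1}$ and to the points $x^t$ with $t<i$, and answer query $t$ using the links $i\le t$ only. The other links vanish at $x^t$ together with their first three derivatives. So the answers are those of $F$, and $\ip{v_j}{x^{j-1}}=0$.
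\end{proof}

\noindent Note that a polynomial of degree $d$ has $L_p=0$ for all $p\ge d$. Hence, by (c), Theorem \ref{th:tensor} has no deterministic counterpart for $p\ge4$. By (b), for $p\ge6$ the total number of second-order calls must grow like a power of $n$, and the best exponent tends to $1/3$ as $p\to\infty$.

\section{Conclusions}
We have shown that a convex majorization-minimization step of any fixed order can be computed from polylogarithmically many Hessians and $\tO(n^{1/3})$ gradients. This yields the optimal iteration count of tensor methods without derivatives of order higher than two, and an algorithm for convex polynomials that is polynomially faster than cutting planes. The gradient exponent is optimal for polynomial-like functions, and randomization cannot be avoided. Several questions remain open. For convex polynomials of a fixed even degree $d$, we locate the optimal exponent only between $\frac{d-4}{3d+2}$ and $\frac{d-2}{3d-2}$. We have not optimized the constants, which grow at least exponentially with $d$, and we have not studied finite precision. Constraints and nonsmooth composite terms, which the framework of \cite{NL} allows, are not covered.

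\begin{thebibliography}{99}\small
\bibitem{AKPS} D. Adil, R. Kyng, R. Peng and S. Sachdeva, \textit{Fast algorithms for $\ell_p$-regression}, arXiv:2211.03963.
\bibitem{ACZ} A. A. Ahmadi, A. Chaudhry and J. Zhang, \textit{Higher-order Newton methods with polynomial work per iteration}, Adv. Math., 452 (2024).
\bibitem{AN} M. Ahookhosh and Yu. Nesterov, \textit{High-order methods beyond the classical complexity bounds: inexact high-order proximal-point methods}, Math. Program., 208 (2024).
\bibitem{ASS} Y. Arjevani, O. Shamir and R. Shiff, \textit{Oracle complexity of second-order methods for smooth convex optimization}, Math. Program., 178 (2019).
\bibitem{Berthet} Q. Berthet, M. Blondel, O. Teboul, M. Cuturi, J.-P. Vert and F. Bach, \textit{Learning with differentiable perturbed optimizers}, NeurIPS, 2020.
\bibitem{BJLLS} S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li and A. Sidford, \textit{Complexity of highly parallel non-smooth convex optimization}, NeurIPS, 2019.
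\bibitem{Bullins} B. Bullins, \textit{Fast minimization of structured convex quartics}, arXiv:1812.10349.
\bibitem{CHJJS} Y. Carmon, D. Hausler, A. Jambulapati, Y. Jin and A. Sidford, \textit{Optimal and adaptive Monteiro--Svaiter acceleration}, NeurIPS, 2022.
\bibitem{DG} N. Doikov and G. N. Grapiglia, \textit{On the complexity of lower-order implementations of higher-order methods}, arXiv:2510.07992.
\bibitem{DN} R.-A. Dragomir and Yu. Nesterov, \textit{Convex quartic problems: homogenized gradient method and preconditioning}, arXiv:2306.17683.
\bibitem{HAK} E. Hazan, A. Agarwal and S. Kale, \textit{Logarithmic regret algorithms for online convex optimization}, Mach. Learn., 69 (2007).
\bibitem{JLS} A. Jambulapati, Y. P. Liu and A. Sidford, \textit{Improved iteration complexities for overconstrained $p$-norm regression}, arXiv:2111.01848.
\bibitem{JLSW} H. Jiang, Y. T. Lee, Z. Song and S. C. Wong, \textit{An improved cutting plane method for convex optimization, convex-concave games, and its applications}, STOC, 2020.
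\bibitem{KG} D. Kovalev and A. Gasnikov, \textit{The first optimal acceleration of high-order methods in smooth convex optimization}, NeurIPS, 2022.
\bibitem{LMP} M. Li, G. L. Miller and R. Peng, \textit{Iterative row sampling}, FOCS, 2013.
\bibitem{LZXYF} Y. Liu, H. Zhao, Y. Xu, P. Yue and C. Fang, \textit{Accelerated gradient algorithms with adaptive subspace search for instance-faster optimization}, arXiv:2312.03218.
\bibitem{MP} A. Mokhtari and F. Patitucci, \textit{Improved gradient complexity for quasi-Newton proximal extragradient methods via certified curvature reuse}, arXiv:2610.40608.
\bibitem{MS} R. D. C. Monteiro and B. F. Svaiter, \textit{An accelerated hybrid proximal extragradient method for convex optimization and its implications to second-order methods}, SIAM J. Optim., 23 (2013).
\bibitem{NZ} G. Narkiss and M. Zibulevsky, \textit{Sequential subspace optimization method for large-scale unconstrained problems}, technical report, Technion, 2005.
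\bibitem{NL} I. Necoara and D. Lupu, \textit{A systematic approach to general higher-order majorization-minimization algorithms for (non)convex optimization}, arXiv:2010.13893.
\bibitem{Nem} A. Nemirovski, \textit{On parallel complexity of nonsmooth convex optimization}, J. Complexity, 10 (1994).
\bibitem{NY} A. Nemirovski and D. Yudin, \textit{Problem Complexity and Method Efficiency in Optimization}, Wiley, 1983.
\bibitem{NesImp} Yu. Nesterov, \textit{Implementable tensor methods in unconstrained convex optimization}, Math. Program., 186 (2021).
\bibitem{NesSearch} Yu. Nesterov, \textit{Inexact high-order proximal-point methods with auxiliary search procedure}, SIAM J. Optim., 31 (2021).
\bibitem{NesSuper} Yu. Nesterov, \textit{Superfast second-order methods for unconstrained convex optimization}, J. Optim. Theory Appl., 191 (2021).
\bibitem{NesQuartic} Yu. Nesterov, \textit{Quartic regularity}, arXiv:2201.04852.
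\bibitem{Sim} M. Simchowitz, \textit{On the randomized complexity of minimizing a convex quadratic function}, arXiv:1807.09386.
\bibitem{SSW} L. Slot, D. Steurer and M. Wiedmer, \textit{Hesse's redemption: efficient convex polynomial programming}, arXiv:2511.03440.
\bibitem{Tropp} J. A. Tropp, \textit{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math., 12 (2012).
\end{thebibliography}

\end{document}
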